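\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hc}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\tV}{\widetilde{\mathcal V}}
\newcommand{\bS}{\mathbf S}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\bE}{\mathbf E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ve}{\varepsilon}
\newcommand{\chH}{\check H}
\newcommand{\chB}{\check B}
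\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Rep}{\mathrm{Rep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Real Affine Flag Manifolds and Exotic Steinberg Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_\R$ be a real reductive group whose minimal parabolic subgroup is connected. We identify the monoidal category of Iwahori-equivariant constructible sheaves on the affine flag manifold of $G_\R$ with a category of coherent sheaves on a Steinberg stack for Nadler's dual group $\chH$. If all restricted roots have even multiplicity, the stack is built from the Lie algebra of $\chH$. In the remaining simple cases, which include $U(p,q)$, $Sp(p,q)$, $SO^*(2n)$ and three exceptional forms, it is built from Kato's exotic representation of the symplectic group.
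\end{abstract}

\maketitle

\section{Introduction}

The dual of a complex reductive group appears twice in the topology of its loop group. The geometric Satake equivalence \cite{MV} finds its representations among sheaves on the loop Grassmannian. Bezrukavnikov's theorem \cite{B} finds coherent sheaves on its Steinberg variety among sheaves on the affine flag variety. The second theorem categorifies the Kazhdan--Lusztig description of the affine Hecke algebra \cite{KL}, and is the basic ramified case of local geometric Langlands duality.

Nadler \cite{N} proved a form of the first theorem for a real reductive group $G_\R$. He attached to it a complex reductive group $\chH$, whose representations are realized by perverse sheaves on the real loop Grassmannian. Here we prove the second theorem for every $G_\R$ whose minimal parabolic subgroup is connected.

The Schubert cells of a real affine flag manifold can have dimensions of both parities. In general there is then no middle perversity, and no theory of weights is available. The answer reflects this. As soon as odd cells occur, the Lie algebra of $\chH$ has to be replaced by the exotic representation, which Kato \cite{K} introduced to study affine Hecke algebras with three parameters.

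We first describe the dual side, and then state the results.

\subsection{The dual variety}\label{ssdual}

Let $K\subset G_\R$ be a maximal compact subgroup, and let $M\subset K$ be the centralizer of a maximal split torus. \emph{We assume throughout that $M$ is connected.} Equivalently, the minimal parabolic subgroup is connected in the classical topology. Each non-compact simple ideal of $\fg_\R$ is then of one of two types, and we attach to it a graded representation of $\chH$.

An ideal is of \emph{even type} if all its restricted roots have the same even multiplicity $m$. These are the complex simple Lie algebras, $\mathfrak{su}^*(2n)$, $\mathfrak{so}(2k+1,1)$ and $\mathfrak e_{6(-26)}$. We take the coadjoint representation of the corresponding factor of $\chH$, with coordinates of degree $m$.

An ideal is of \emph{exotic type} if its restricted roots are
$$
\pm\ve_i\pm\ve_j,\qquad \pm\ve_i,\qquad \pm2\ve_i\qquad (1\le i,j\le n,\ i\ne j),
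$$
with multiplicities $a,b,c$, where $a$ and $b$ are even and $c$ is odd. We allow $b=0$. These ideals are listed in Table~1. The corresponding factor of $\chH$ is $Sp(L)$, for a symplectic space $(L,\omega)$ of dimension $2n$. We take Kato's representation
$$
\Lambda^2_0L\oplus L\oplus L .
$$
Its points are triples $(x,v_1,v_2)$, where $x$ is a traceless self-adjoint endomorphism of $L$. The coordinates of $x$, $v_1$, $v_2$ are given degrees $a$, $b/2+1$, $b/2+c$.

\begin{table}[h]\centering
$
\begin{array}{|l|c|l|l|}
\hline
\fg_\R & n & (a,b,c) & \text{degrees of } (x,v_1,v_2)\\
\hline
\mathfrak{su}(n,n+k) & n & (2,2k,1) & (2,k+1,k+1)\\
\mathfrak{sp}(n,n+k) & n & (4,4k,3) & (4,2k+1,2k+3)\\
\mathfrak{so}^*(4n) & n & (4,0,1) & (4,1,1)\\
\mathfrak{so}^*(4n+2) & n & (4,4,1) & (4,3,3)\\
\mathfrak{so}(2k,1) & 1 & (-,0,2k-1) & (-,1,2k-1)\\
\mathfrak{so}(2k,2),\ k\geq2 & 2 & (2k-2,0,1) & (2k-2,1,1)\\
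\mathfrak e_{6(-14)} & 2 & (6,8,1) & (6,5,5)\\
\mathfrak e_{7(-25)} & 3 & (8,0,1) & (8,1,1)\\
\mathfrak f_{4(-20)} & 1 & (-,8,7) & (-,5,11)\\
\hline
\end{array}
$
\medskip
\caption{Simple Lie algebras of exotic type. A compact center may be needed to make $M$ connected: one takes $U(n,n)$ rather than $SU(n,n)$.}
\end{table}

Let $V$ be the product of these representations with a graded vector space $V_0$ on which $\chH$ acts trivially. The degrees of $V_0$ are fixed by requiring that the zero weight space of $V$ have coordinate ring $H^*(BM)$. Let $\chB\subset\chH$ be the negative Borel subgroup, and let $V^-\subset V$ be the sum of the non-positive weight spaces. Set
$$
\cV=V/\chH,\qquad \tV=V^-/\chB,\qquad \St=\tV\times_{\cV}\tV .
$$
The fiber product is derived, and the gradings are treated as cohomological gradings, as explained in Section~\ref{ssgraded}.

The projection $\pi:\tV\to\cV$ is the Grothendieck--Springer map or its exotic analogue. Kato works with the nilpotent version, which uses the strictly negative weights. The two versions are exchanged by linear Koszul duality \cite{MR}.

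\subsection{Sketch of geometry}

Let $\cG=G(\R((t)))$ and $\cG^+=G(\R[[t]])$, and let $\cI\subset\cG^+$ be the preimage of the minimal parabolic subgroup. Put $\Gr=\cG/\cG^+$ and $\Fl=\cG/\cI$. We consider three equivariant derived categories of compactly supported constructible sheaves with complex coefficients:
$$
\bS=D_{\cG^+}(\Gr),\qquad \bM=D_{\cI}(\Gr),\qquad \bH=D_{\cI}(\Fl).
$$
Under convolution $\bS$ and $\bH$ are monoidal, and $\bM$ is an $(\bH,\bS)$-bimodule. Our main theorem describes the affine Hecke category $\bH$.

\begin{Theorem}\label{tmain}
There is a monoidal equivalence
$$
\bH\simeq\Coh(\St).
$$
It takes the Wakimoto sheaves to the line bundles on the diagonal, and the constant sheaf on the finite flag manifold $K/M\subset\Fl$ to the structure sheaf.
\end{Theorem}

\begin{Example}
Take $G_\R=U(1,1)$ and ignore $V_0$. Then $V=\C^2\oplus\C^2$, and $\pi$ is a small resolution of the quadric cone $\omega(v_1,v_2)=0$. The finite flag manifold is a circle. Its degree one cohomology class comes from the derived self-intersection of the cone in $V$.
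\end{Example}

Theorem~\ref{tmain} is deduced from the next two.

\begin{Theorem}\label{tmodule}
There is a monoidal equivalence $\bS\simeq\Perf(\cV)$, and a compatible equivalence of module categories $\bM\simeq\Perf(\tV)$.
\end{Theorem}

\begin{Theorem}\label{tcent}
Convolution identifies $\bH$ with the category of exact $\bS$-linear endofunctors of $\bM$.
\end{Theorem}

For complex groups, Theorem~\ref{tmodule} goes back to \cite{ABG,BF}, and Theorem~\ref{tmain} is a Koszul dual form of \cite{B}. For other groups, the earlier results known to us concern $\bS$. Chen and Nadler \cite{CN} identified it with the relative Satake category of the symmetric variety, whose shape is predicted by \cite{BZSV}. It was computed in even type in \cite{CMNO,CO}; see also \cite{D} for rank one. Chen, Devalapurkar, Macerato and Nadler \cite{CDMN} computed it as a dg category for $U(p,q)$ and announced the other Hermitian cases. The observation that Kato's representation appears at the spherical level is theirs. We need the monoidal structure and all of Table~1, so we give a separate argument for $\bS$ in exotic type. Groups with disconnected $M$, such as the split simple groups of higher rank, are not treated here.

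Several ideas are borrowed. The Wakimoto sheaves, due to Mirkovi\'c, are used as in \cite{AB}, and the homogeneous coordinate ring as in \cite{ABG}. Localization in codimension one follows \cite{BF}. The strategy of recognizing a Hecke category as a category of endofunctors appears in \cite{B,CD,DT}, and its coherent side in \cite{BNP}.

Two observations take the place of perversity and weights. First, the homogeneous coordinate ring of $\tV$ corresponds to a sum of costandard sheaves, and the mapping spaces which govern its multiplication are discrete. Thus $\bM$ is determined by $\bS$, and no further formality theorem is needed. Second, modulo sheaves that come from $\Gr$, every object of $\bH$ can be moved arbitrarily far down a filtration by Wakimoto sheaves. Both halves of Theorem~\ref{tcent} then follow from one vanishing statement.

\subsection{Organization of paper}

Section~\ref{sprel} fixes notation and recalls the results we use. Section~\ref{sfus} constructs an $E_2$-structure on $\bS$. Section~\ref{sext} computes its Ext algebra and identifies $\bS$. Section~\ref{swak} introduces the Wakimoto filtration. Section~\ref{smod} completes the proof of Theorem~\ref{tmodule}. Section~\ref{shecke} proves Theorems~\ref{tcent} and~\ref{tmain}.

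\section{Preliminaries}\label{sprel}

\subsection{Notation}

Let $G$ be a connected reductive algebraic group over $\R$, with $G_\R=G(\R)$. Write $\fg_\R=\mathfrak k\oplus\fp$ for the Cartan decomposition. Let $\fa\subset\fp$ be the Lie algebra of the maximal split torus, $\Lambda$ its cocharacter lattice, and $W$ the little Weyl group. With $m_\alpha$ the multiplicity of a restricted root, put
$$
d(\lambda)=\tfrac12\sum_{\alpha>0}m_\alpha\,\alpha(\lambda).
$$
Every standard Levi subgroup of $G_\R$ has the same group $M$, and so is connected. We write $R=H^*(BK)$ and $R_M=H^*(BM)$.

If $m_\alpha$ is odd, then $\alpha$ is a real root, and $\alpha^\vee(-1)\in M$ acts on the root space $\fg_\beta$ by $(-1)^{\beta(\alpha^\vee)}$. Its determinant there is $1$, since $M$ is connected. Hence non-proportional roots of odd multiplicity are orthogonal. The two lists of Section~\ref{ssdual} now follow from Araki's table \cite{Ar}. In exotic type, we write $e_i\in\Lambda$ for the coroot of $2\ve_i$.

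Derived categories are regarded as $\C$-linear stable $\infty$-categories. We write $\Hom$ for the complex of morphisms, $\Ext$ for its total cohomology, and $\langle\,\cdots\rangle$ for the thick subcategory generated by a collection of objects.

\subsection{Constructible sheaves}\label{ssconstr}

We treat infinite-dimensional spaces as in \cite[\S2.2]{N}, and use the six operations in their $\infty$-categorical form \cite{HM}. Let $\mathbf 1\in\bH$, $o\in\bM$ and $\delta\in\bS$ be the skyscrapers at the base points.

Since $\Gr$ and $\Fl$ are ind-compact, Verdier duality and inversion provide adjoints for convolution, up to shift. Thus $\bH$ and $\bS$ are rigid, and each $X\in\bM$ has a right adjoint $X^\vee$, a sheaf on $\cG^+\backslash\cG/\cI$. It satisfies
$$
\Hom(X*F,Y)=\Hom(F,X^\vee*Y),\qquad \Hom(Y*X^\vee,F')=\Hom(Y,F'*X)
$$
for $F\in\bS$, $Y\in\bM$ and $F'\in\bH$. The functor $o*$ forgets equivariance. Its right adjoint $\Av=o^\vee*$ is the pushforward along $\cI\backslash\Gr\to\cG^+\backslash\Gr$, and $o*o^\vee=\C_{K/M}$.

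For $\lambda$ dominant, let $\Gr^\lambda$ be the $\cG^+$-orbit of $t^\lambda$. It has dimension $2d(\lambda)$, and is a vector bundle over the $K$-orbit of $t^\lambda$ \cite[Proposition 3.6.1]{N}. The maximally split Cartan subgroup of $G_\R$ is connected, so the lattice $\sigma(\Lambda_T)$ of \cite{N} is all of $\Lambda$. In particular, $d(\lambda)$ is an integer \cite[Lemma 3.9.1]{N}. The stabilizers are connected, so the intersection cohomology sheaves $\IC_\lambda$ generate $\bS$. Let $\bQ\subset\bS$ consist of their finite direct sums.

\begin{Theorem}[{\cite[Theorems 8.5.1, 10.6.1, Corollaries 8.8.2, 10.6.2]{N}}]\label{tN}
The category $\bQ$ is closed under convolution. There is a connected reductive group $\chH$, with weight lattice $\Lambda$ and Weyl group $W$, such that convolutions of the $\IC_\lambda$ decompose as do tensor products of its irreducible representations $L_\lambda$. The hypercohomology $\hc(\IC_\lambda)$ is $L_\lambda$, with the weight $\nu$ in degree $d(\nu)$.
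\end{Theorem}

By \cite[Theorem 10.6.1]{N}, the roots of $\chH$ are the restricted coroots in even type, and are $\pm e_i\pm e_j$, $\pm2e_i$ in exotic type. In the latter case $L=L_{e_1}$. In both cases $d$ is even on the roots.

\begin{Theorem}[{\cite[\S1.2.4, \S9]{CY}, with \cite[Theorem 1.1]{CN}}]\label{tparity}
The stalks of $\IC_\lambda$ vanish in degrees not congruent to $d(\lambda)$ modulo $2$.
\end{Theorem}

It follows that $\Ext(\IC_\lambda,\delta)$ and $\Ext(\delta,\IC_\lambda)$ are free $R$-modules, in degrees congruent to $d(\lambda)$. These degrees are positive if $\lambda\neq0$.

\subsection{Graded stacks}\label{ssgraded}

Place the weight $\nu$ of any representation of $\chH$ or $\chB$ in cohomological degree $d(\nu)$. Give a coordinate on $V$ of weight $\nu$ and degree $e$ the cohomological degree $d(\nu)+e$. Then $\C[\chH]$, $\C[\chB]$, $\C[V]$ and $\C[V^-]$ lie in even degrees. We regard them as commutative dg algebras with zero differential.

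For a quotient stack built from these, $\QCoh$ is the category of equivariant dg modules, and $\Perf$ is its subcategory of compact objects. The subcategory $\Coh$ consists of the dg modules whose total cohomology is finitely generated. We put $\Rep=\QCoh(\mathrm{pt}/\chH)$.

This is the shearing of \cite[Appendix A]{AG} and \cite[\S6]{BZSV}. Shearing is a symmetric monoidal autoequivalence on categories with a $\mathbb G_m$-action. So the usual facts about pullback, pushforward, compact generation and restriction to open substacks remain valid. In particular, by \cite[Theorem 4.7]{BFN}, convolution gives a monoidal equivalence
\begin{equation}\label{eBFN}
\QCoh(\St)\simeq\End_{\QCoh(\cV)}(\QCoh(\tV)).
\end{equation}
On the smooth stacks we use, $\Coh=\Perf$. Indeed, a dg module with finitely generated cohomology over a regular graded ring is dualizable, and the unit is compact.

Let $\cB=\chH/\chB$. We write $\cO(\mu)$ for the line bundle of a character $\mu\in\Lambda$, so that $H^0(\cB,\cO(\lambda))=L_\lambda$. The stack $\chB\backslash\chH/\chB$ is affine over $\mathrm{pt}/(\chB\times\chB)$, so its perfect complexes are generated by line bundles. Hence there is a finite set $\Pi\subset\Lambda$ such that, equivariantly on $\cB\times\cB$,
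\begin{equation}\label{ediag}
\cO_{\mathrm{diag}}\in\langle\,\cO(\mu)\boxtimes\cO(\mu'):\mu,\mu'\in\Pi\,\rangle .
\end{equation}

\begin{Lemma}\label{lcoh}
An object $X\in\QCoh(\tV)$ is perfect if and only if $\pi_*X(\mu)$ is perfect for all $\mu$. Under \eqref{eBFN}, $\Coh(\St)$ consists of the functors which preserve $\Perf(\tV)$.
\end{Lemma}

\begin{proof}
Let $\mathcal Y$ be $\cV$ or $\tV$, and let $f:\mathcal Y'\to\mathcal Y$ be the associated bundle with fiber $\cB$. The stack $\mathcal Y'$ is smooth, and contains $\tV$, respectively $\St$, as a closed substack. An object on this substack is coherent if and only if its pushforward $X'$ to $\mathcal Y'$ is perfect. The functor $f_*$ preserves perfect objects, and \eqref{ediag} gives $X'\in\langle\cO(\mu)\otimes f^*f_*X'(\mu')\rangle$. So $X'$ is perfect if and only if all $f_*X'(\mu)$ are. Finally, the $\cO(\mu)$ generate $\Perf(\tV)$.
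\end{proof}

\section{Fusion}\label{sfus}

In this section we combine convolution with fusion along the real line. We parametrize configurations by their gaps, a device familiar from \cite{LT}.

\subsection{The $E_2$-structure}

\begin{Proposition}\label{pE2}
Convolution on $\bS$ extends to an $E_2$-monoidal structure.
\end{Proposition}

\begin{proof}
Let $U_k$ be the cube of points $(y_1,\ldots,y_k)\in\R^k$ with $y_1=0$ and all gaps $y_{i+1}-y_i$ in $[0,1]$. Over it we have the real Beilinson--Drinfeld Grassmannian \cite[\S4]{N} and its arc group. Equivariant constructible sheaves on this family form a monoidal category under fiberwise convolution, and restriction to a face is monoidal. Placing $F\in\bS$ at $y_i$, by means of the coordinate $t-y_i$, gives an object $F^{(i)}$. Let $\bS_k$ be the thick monoidal subcategory generated by these objects.

Let $j$ be the inclusion of the locus where all gaps are positive. We claim that $F\simeq j_*j^*F$ for $F\in\bS_k$. A generator is the proper pushforward of a twisted product. Locally, the twisted product is the external product of a fixed complex with the constant sheaf on $U_k$. The claim holds for that constant sheaf, and so for $F$.

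Where the gaps are positive, factorization identifies our family with the constant family with fiber $\Gr^k$. The generators become constant families of external products. By the claim and the K\"unneth formula, restriction to the vertex where all gaps equal $1$ is a monoidal equivalence $\bS_k\simeq\bS^{\otimes k}$.

The face where the $i$th gap is $0$ is $U_{k-1}$. The face where it is $1$ is $U_i\times U_{k-i}$. By factorization and translation, these identifications extend to the Grassmannians and arc groups, and they are strictly compatible with one another. Faces of the first kind make $k\mapsto\bS_k$ a functor on finite ordered sets and monotone surjections. Faces of the second kind give coherently associative equivalences $\bS_k\simeq\bS_i\otimes\bS_{k-i}$. This is the structure of a non-unital associative algebra in monoidal categories, and $\delta$ provides a quasi-unit. We conclude by \cite[\S5.4.3 and Theorem 5.1.2.2]{HA}.
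\end{proof}

\subsection{The action of the dual group}\label{ssA}

\begin{Proposition}
There is an $E_2$-monoidal functor $\Rep\to\Ind\bS$ which takes $L_\lambda$ to $\IC_\lambda$.
\end{Proposition}

\begin{proof}
There are no negative Ext groups in $\bQ$, so it is an ordinary braided category. For $F,F'\in\bQ$, cup product on the convolution space gives an associative pairing
$$
\hc_K(F)\otimes\hc_K(F')\to\hc_K(F*F').
$$
The braiding is obtained by extending the evident isomorphism $F^{(1)}*F'^{(2)}\simeq F'^{(2)}*F^{(1)}$ across $U_2$. Cup products are defined over all of $U_2$, and a class there is determined by its restriction to the vertex. Hence the braiding takes $u\cdot u'$ to $(-1)^{|u||u'|}u'\cdot u$. In particular, the pairing is $R$-bilinear.

By Theorem~\ref{tN}, each $\hc(\IC_\lambda)$ lies in a single parity. So $\hc_K(F)$ is free over $R$, with reduction $\hc(F)$. By the Leray--Hirsch theorem, the pairing reduces to an isomorphism $\hc(F)\otimes\hc(F')\simeq\hc(F*F')$.

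Thus $\hc$ is a faithful braided functor to graded vector spaces, and $\bQ$ is symmetric. After changing signs by parity, $\bQ$ is neutral Tannakian. Its group has the representation semiring of $\chH$. It is therefore isomorphic to $\chH$, with the same labelling of simple objects \cite[Theorem 1.2]{KLV}. Restoring the signs gives the convention of Section~\ref{ssgraded}. Since $\bQ$ is semisimple, its inclusion in $\bS$ extends to $\Rep$.
\end{proof}

The right adjoint of this functor takes $\delta$ to an $E_2$-algebra $\mathsf A$ in $\Rep$. The right adjoint is continuous, linear and conservative. Hence $\Ind\bS$ is monoidally equivalent to the category of $\mathsf A$-modules in $\Rep$ \cite[\S4.8.5]{HA}. The cohomology of $\mathsf A$ is
$$
A=\bigoplus_\lambda L_\lambda\otimes\Ext(\IC_\lambda,\delta).
$$
By Theorem~\ref{tparity}, it lies in even total degrees. So $A$ is a commutative $\chH$-algebra, free over $A^{\chH}=R$, and
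$$
\Ext(\IC_\lambda,\IC_\mu)=\Hom_{\chH}(L_\lambda,L_\mu\otimes A).
$$

\section{The Ext algebra}\label{sext}

In this section we identify $A$ with $\C[V]$, and deduce the first half of Theorem~\ref{tmodule}. Until Section~\ref{ssformal}, degree means Ext degree.

\subsection{Reduction to exotic type}

\begin{Theorem}\label{tA}
For a suitable $V_0$, there is an isomorphism of graded $\chH$-algebras $A\simeq\C[V]$.
\end{Theorem}

That $V_0$ is as stated in the introduction will be confirmed at the end of Section~\ref{smod}.

Only the neutral component of $\Gr$ contributes to $A$. It is the product of the loop Grassmannians of the simply connected non-compact simple factors of $G$. The group $K$ is isogenous to the product of their maximal compact subgroups with a group $K_0$ that acts trivially. So $A=H^*(BK_0)\otimes\bigotimes_iA_i$, where $A_i$ depends only on the $i$th factor. A graded tensor factor of a polynomial ring is polynomial. It therefore suffices, for each factor, to treat one group in which it is the only non-compact simple factor.

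In even type, the theorem is proved in \cite{ABG,BF} for complex groups, in \cite{CMNO} for $GL_n(\mathbb H)$, and in \cite[\S5]{CO} for the Lorentzian and octonionic groups. From here through Section~\ref{ssloc}, we assume that $\fg_\R$ has one non-compact simple ideal, of exotic type. If $n=1$, we give $a$ any positive even value.

\subsection{Compact subgroups}

\begin{Lemma}\label{lRM}
We have $R_M=R_0\otimes\C[x_1,\ldots,x_n]/(\sum x_i)$, where $R_0$ is a polynomial ring fixed by $W$, and the $x_i$ have degree $a$ and are permuted through $W\to S_n$.
\end{Lemma}

\begin{proof}
For a simple reflection $s$, let $K_s$ be the maximal compact subgroup of the corresponding Levi subgroup. Then $K_s/M$ is a sphere. For the last simple reflection, its dimension $b+c$ is odd. The Gysin sequence shows that $H^*(BK_s)\to R_M$ is surjective, so $s$ acts trivially. Thus $W$ acts through $S_n$.

For the other simple reflections, the dimension is $a$. Then $R_M$ has a basis over $H^*(BK_s)$ consisting of $1$ and the vertical Euler class, and $s$ negates the Euler class. So transpositions act by reflections on the indecomposables of $R_M$, with roots of degree $a$.

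Let $K'$ be maximal compact in the Levi subgroup of type $A_{n-1}$. Then $K'/M$ has $n!$ cells, all of even dimension, and $S_n$ acts freely on it. Its cohomology is therefore the regular representation, and is a quotient of $R_M$. So $S_n$ acts faithfully on $R_M$. It follows that the indecomposables are the sum of the standard representation and a trivial one. Lift them equivariantly to $R_M$.
\end{proof}

Let $G_1\subset G_\R$ be the centralizer of $e_1$, with maximal compact subgroup $K_1$ and little Weyl group $W_1$. Put $R_1=H^*(BK_1)$. If $n>1$, then $G_1$ is of exotic type, with rank $n-1$ and the same multiplicities. If $n=1$, then $K_1=M$. Let $T_1$ be a maximal torus of $K_1$, and let $Z$ be its centralizer in $G_\R$.

\begin{Lemma}\label{lZ}
The derived Lie algebra of $Z$ is $\mathfrak{sl}_2(\R)$, with coroot $e_1$. The group $T=Z\cap K$ is a maximal torus of $K$, in which $T_1$ has codimension one. The centralizer of $e_1$ in $T$ is $T_1$, so $Z$ satisfies our standing assumption.
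\end{Lemma}

\begin{proof}
The real roots $2\ve_2,\ldots,2\ve_n$ are strongly orthogonal, so the derived Lie algebra of $G_1$ has a compact Cartan subalgebra. Hence the centralizer of $T_1$ in $\fg_1$ is a Cartan subalgebra $\ft_1\oplus\R e_1\oplus\fa_0$, with $\fa_0$ central in $\fg_\R$. The roots of $Z$ vanish on the hyperplane $\ft_1\oplus\fa_0$, so there is at most one pair of them. There is one, because $T_1$ fixes a vector in the odd-dimensional space $\fg_{2\ve_1}$. The other assertions follow, since centralizers of tori in connected compact groups are connected.
\end{proof}

\begin{Lemma}\label{lfiber}
The ring $R_1$ has the same fraction field as the image of $R$ in it. If the fiber of $\Spec R_1\to\Spec R$ over a point has length at least $n$, then that point lies in the image of $\Spec R_M$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lZ}, $R_1$ is a Cohen--Macaulay $R$-module of codimension one, so it has a two-term free resolution. Take $\xi\in\ft\otimes\C$, and let $T_\xi\subset T$ be the smallest subtorus whose complexified Lie algebra contains $\xi$. By the localization theorem \cite[\S3.5]{AP}, the total Betti number of $(K/K_1)^{T_\xi}$ is
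$$
\dim\operatorname{Tor}_*^R(R_1,\C_\xi)=2\dim(R_1\otimes_R\C_\xi).
$$
The fixed set is $\operatorname{Ad}(K)e_1\cap\fp^{T_\xi}$, a union of real flag manifolds of the centralizer of $T_\xi$. Conjugate so that a maximal abelian subspace $\fa'$ of $\fp^{T_\xi}$ lies in $\fa$. The Bruhat cells of the fixed set are then indexed by $\{\pm e_i\}\cap\fa'$. So the length of the fiber is at most the number of $e_i$ in $\fa'$.

If $T_\xi=T_1$, this number is one, which gives the first assertion. If the number is $n$, then $T_\xi\subset M$, which gives the second.
\end{proof}

\subsection{The smallest Schubert variety}

Let $P=\IC_{e_1}$. Then $\Ext(\delta,P)$ and $\Ext(P,P)$ are the spaces of covariants on $\Spec A$ with values in $L$ and $\End L$.

A self-adjoint endomorphism $x$ of $L$ has a Pfaffian characteristic polynomial $p(z)$. It is monic of degree $n$, and $p(x)=0$. Given also vectors $v_1,v_2$, define a polynomial $q(z)$ of degree less than $n$ by
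$$
q(z)/p(z)=\omega(v_1,(z-x)^{-1}v_2).
$$
Note that $\omega(v,x^iv)=0$ for every $v$. We write $h$ for Hilbert series.

\begin{Proposition}\label{psmall}
There are a traceless self-adjoint $x\in\Ext(P,P)$ of degree $a$, and $v_1,v_2\in\Ext(\delta,P)$ of degrees $b/2+1$ and $b/2+c$, with the following properties.
\begin{enumerate}
\item Over $R$, the $x^iv_j$ span $\Ext(\delta,P)$. The powers of $x$ and the composites $P\to\delta\to P$ span $\Ext(P,P)$.
\item We have $R_1=R[z]/(p,q)$, and the image of $p$ in $R_M[z]$ is $\prod_i(z-x_i)$.
\item The map $R\to R_M^W$ is surjective, and
$$
h(R_M)=h(R)\prod_{i=1}^n\frac{(1-u^{ai})(1-u^{b+c+1+a(i-1)})}{1-u^a}.
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
We may assume by induction that (3) holds for $G_1$. For $n=1$ this assumption is trivial.

The support of $P$ is $\Gr^{e_1}\cup\{t^0\}$. It is the one-point compactification of a vector bundle of rank $c$ over $K/K_1$. Let $i$ be the inclusion of $t^0$, and put
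$$
N=H_K^*(i^!P)=\Ext(\delta,P),\qquad N'=H^*_K(i^*P),\qquad d_1=d(e_1)=a(n-1)+b/2+c.
$$
The equivariant cohomology of $P$ on the link is $C=H^*_{K_1}(S^{c-1})[d_1]$. Since $c$ is odd, $C$ is free over $R_1$ on generators of degrees $-d_1$ and $-d_1+c-1$. By parity, the standard long exact sequences break into short ones:
$$
0\to N\to N'\to C\to0,\qquad 0\to\Ext(i^*P,i^!P)\to\Ext(P,P)\to R_1\to0 .
$$
The module $N'$ is dual to $\Ext(P,\delta)$, and hence to $N$, and $N\to N'$ is the form $\omega$. This form takes values in the augmentation ideal $R^+$, since $N$ lies in positive degrees. The map $\hc_K(P)\to N'$ has torsion kernel and cokernel, because $K_1$ has smaller rank than $K$. So $N'$ is free of rank $2n$.

As $R_1^{\oplus2}$ is a quotient of $N'$, we have $\dim R_1/R^+R_1\le n$. By induction, $R_1$ surjects onto $R_M^{W_1}$, which is free over $R_M^W$ with basis $1,x_1,\ldots,x_1^{n-1}$. Lift $x_1$ to $R_1$, and then to $x\in\Ext(P,P)$. By Nakayama's lemma, $1,x,\ldots,x^{n-1}$ span $R_1$ over $R$. It follows that $R\to R_M^W$ is surjective, and that the second half of (1) holds.

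Taking adjoints preserves the span of the composites $P\to\delta\to P$, and so induces an $R$-algebra involution of $R_1$. This involution is trivial by Lemma~\ref{lfiber}. We may therefore replace $x$ by its self-adjoint part. The image of $p$ in $R_M[z]$ is $W$-invariant and vanishes at $x_1$, so it equals $\prod(z-x_i)$. In particular, the trace of $x$ maps to zero in $R_M$, and we may replace $x$ by its traceless part.

Let $g_1,g_2\in N'$ lift the generators of $C$. Since $N\subset R^+N'$, the $2n$ elements $x^ig_j$ with $i<n$ span $N'$, and hence form a basis. So $N'$ is free of rank two over $\widetilde R=R[z]/(p)$. The $R$-dual of $\widetilde R$ is free over $\widetilde R$ on the functional $f\mapsto\Res(f/p)$, which has degree $-a(n-1)$. Hence $N$ is free over $\widetilde R$ on elements $v_1,v_2$ of the stated degrees. This proves (1).

We have $\omega(v_1,f(x)v_2)=\Res(fq/p)$. So in suitable bases over $\widetilde R$, the map $N\to N'$ is multiplication by $q$. Thus $q$ is not a zero divisor in $\widetilde R$, and $C\simeq(\widetilde R/q)^{\oplus2}$. Comparing annihilators gives $R_1=\widetilde R/q$, which proves (2). If $z$ has degree $a$, then $p$ and $q$ have degrees $an$ and $b+c+1+a(n-1)$. The formula in (3) now follows from the one for $G_1$.
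\end{proof}

\subsection{Invariants}

Put $V_0=\Spec R_0$, and lift the generators of $R_0$ to $R$. Together with $x,v_1,v_2$, they define a homomorphism of graded $\chH$-algebras
$$
\phi:\C[V]\to A .
$$
The polynomials $p$ and $q$ are already defined on $V$. Let $R'$ be the polynomial ring over $R_0$ on their $2n-1$ non-constant coefficients, and let $D\in R'$ be their resultant.

\begin{Proposition}\label{pinv}
The map $R'\to R$ is an isomorphism, and $\C[V]$ is free over $R$. The map $\phi$ is injective, and becomes an isomorphism after inverting $D$.
\end{Proposition}

\begin{proof}
Consider a point of $\Spec R$ over the origin of $\Spec R'$. There $q=0$, so the fiber of $\Spec R_1$ has length $n$. By Lemma~\ref{lfiber}, the point comes from $\Spec R_M$. Since $R'$ surjects onto $R_M^W$, it is the origin. Thus $R$ is finite over $R'$. The two rings have the same Hilbert series by Proposition~\ref{psmall}(3), and hence the same dimension. So $R'\to R$ is injective, and then bijective.

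Next consider a point of $V$ over the origin. There $x$ is nilpotent, and the $x^iv_j$ span an $x$-stable isotropic subspace. This subspace belongs to a complete $x$-stable isotropic flag. So the point is conjugate into the sum of the strictly negative weight spaces, which has dimension $n^2+n$. The fiber thus has dimension at most $2n^2+n=\dim V-\dim\Spec R'$. This gives freeness.

The Gram matrix of the vectors $x^iv_j$ with $i<n$ has determinant $\pm D^2$. Where $D\ne0$, they form a basis of $L$, in which $x$ and $\omega$ are expressed through $p$ and $q$. Hence $V\to\Spec R$ is an $Sp(L)$-torsor over this locus. The group $\chH$ acts on $A$ through $Sp(L)$, with invariants $R$. By descent, $\phi[1/D]$ is an isomorphism. Injectivity follows.
\end{proof}

Since $A$ is free over $R$, we now have $\C[V]\subset A\subset\C[V][1/D]$.

\subsection{Localization}\label{ssloc}

\begin{Lemma}\label{lsl2}
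The map $\phi$ is an isomorphism for the group $Z$.
\end{Lemma}

\begin{proof}
Here $V=V_0\times L\times L$ with $\dim L=2$. The multiplicity space of $L_{ke_1}$ in $\C[V]$ is free on $k+1$ generators of degree $k$. Its multiplicity space in $A$ is free of the same rank, with a basis dual to the stalk cohomology of $\IC_{ke_1}$ at $t^0$. So it suffices to show that this stalk has dimension at least $k+1$ in its lowest degree $-k$.

Let $s=t^{-1}$. The matrices $g\in SL_2(\R[s])$ with $g(0)=1$ form a conical neighborhood of $t^0$, and $\Gr^{ke_1}$ meets it in the matrices of degree $k$. We must show that these form at least $k+1$ connected components.

Let $k\geq1$. The leading coefficient of $g$ has rank one. For $u\in\R^2$ outside its kernel, $s\mapsto[g(s)u]$ is a real rational function of degree $k$. Its topological degree on $\R\mathbb P^1$ is independent of $u$ and locally constant in $g$. By the Euclidean algorithm, every real rational function of degree $k$ arises in this way. The functions $\sum_{j=1}^k\pm(s-j)^{-1}$ have $k+1$ different topological degrees.
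\end{proof}

Let $F$ be an object of a graded monoidal category with unit $\delta$. Call a morphism $\delta\to F^{*k}$ \emph{elementary} if it is built by successively inserting morphisms $\delta\to F^{*j}$ with $j\le2$, each between two factors or at an end. Say that $F$ has property (E) if elementary morphisms span $\Ext(\delta,F^{*k})$ for all $k$. Expanding in components shows that (E) passes from $F$ to any retract of a sum of shifts of $F$ and $\delta$.

Let $P_Z$ be the sheaf $P$ for the group $Z$. It has property (E). Indeed, by Lemma~\ref{lsl2} and the first fundamental theorem for $SL_2$, the morphisms in question are spanned by partial matchings with $v_1$ or $v_2$ in the unmatched places. The Pl\"ucker relation removes crossings.

\begin{proof}[Proof of Theorem~\ref{tA}]
Let $R_{\mathrm{loc}}$ be obtained from $H^*(BT)$ by inverting the homogeneous elements which do not vanish on $\ft_1$. The fixed loci of $T_1$ in $\Gr$ and in the convolution spaces are the corresponding spaces for $Z$. By the localization theorem, restriction $\iota^*$ to the Grassmannian of $Z$ becomes fully faithful and monoidal once all Ext groups are tensored with $R_{\mathrm{loc}}$. We work with these localized groups.

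Let $F$ and $F'$ be the shifts of $\iota^*P$ and $P_Z$ that restrict to $\C$ on the open orbit of their common support. Their stalks at $t^0$ are even and free, and their localized costalks are even. So the identity on the open orbit extends to maps $f:F\to F'$ and $g:F'\to F$. The map $1-gf$ factors through $i_*i^*F$, which is a sum of shifts of $\delta$. Thus $F$ is a retract of a sum of $F'$ and shifts of $\delta$. We conclude that $P$ has property (E) over $R_{\mathrm{loc}}$.

By Proposition~\ref{psmall}(1), the morphisms $\delta\to P^{*j}$ with $j\le2$ come from covariants on $V$. Hence so do all elementary morphisms. Every irreducible representation of $Sp(L)$ occurs in a tensor power of $L$, so $\phi\otimes_RR_{\mathrm{loc}}$ is surjective.

Let $\mathfrak q$ be the kernel of $R\to R_1$. It is the radical of $(D)$, by Proposition~\ref{psmall}(2). We have shown that any element of $A/\C[V]$ is killed by some $r\in R\setminus\mathfrak q$. But $r$ is prime to $D$ and $\C[V]$ is free over $R$, so $r$ acts injectively on $\C[V][1/D]/\C[V]$. Thus $A=\C[V]$.
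\end{proof}

\subsection{Formality}\label{ssformal}

We return to a general $G_\R$ with $M$ connected. The argument by even cells below follows \cite{L}.

\begin{Theorem}\label{tsat}
There is a monoidal equivalence $\Perf(\cV)\simeq\bS$ which takes $L_\lambda\otimes\cO$ to $\IC_\lambda$.
\end{Theorem}

\begin{proof}
Write $\C[V]=\Sym U$, where $U\in\Rep$ lies in even total degrees. By Section~\ref{ssA}, it suffices to lift Theorem~\ref{tA} to a map of $E_2$-algebras $\Sym U\to\mathsf A$.

The $E_2$-indecomposables of an augmented algebra are computed by its double bar construction \cite{BM,GKR}. For $\Sym U$ they are $\bigoplus_{k\ge1}(\Sym^kU)[2k-2]$. By induction on the polynomial degree $k$, the algebra $\Sym U$ is obtained from the free $E_2$-algebra on $U$ by attaching the cells $(\Sym^kU)[2k-2]$ for $k\ge2$.

Begin with the map $U\to\mathsf A$ given by Theorem~\ref{tA}. The obstruction to extending over the $k$th cell is a map $(\Sym^kU)[2k-3]\to\mathsf A$. It vanishes, since $\Rep$ is semisimple, the source is odd and the target is even.
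\end{proof}

From now on we identify $\bS$ with $\Perf(\cV)$.

\section{Wakimoto sheaves}\label{swak}

In this section we filter $\bH$ and $\bM$ by the function $d$.

\subsection{The filtration}

The $\cI$-orbits $\Fl_w$ are cells indexed by the extended Coxeter group $\Lambda\rtimes W$, and the closure of the cell of a simple reflection is a sphere \cite{Mi}. All stabilizers retract onto $M$. Let $\nabla_w$ and $\Delta_w$ be the $*$- and $!$-extensions of the constant sheaf on $\Fl_w$. Each of the two families generates $\bH$.

The following facts are proved as in \cite[\S3.2]{AB}, with these spheres in place of projective lines. If lengths add, then $\nabla_w*\nabla_y\simeq\nabla_{wy}$. The object $\nabla_w$ is invertible, and its inverse is a shift of $\Delta_{w^{-1}}$. In general,
\begin{equation}\label{ebruhat}
\nabla_y*\nabla_w\in\langle\nabla_{yw'}:w'\le w\rangle,\qquad
\nabla_w*\nabla_y\in\langle\nabla_{w'y}:w'\le w\rangle .
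\end{equation}

For $\nu$ dominant, the $\cI$-orbit $\Gr_\nu$ of $t^\nu$ is open and dense in $\Gr^\nu$, and $\ell(t^\nu v)=\ell(t^\nu)+\ell(v)$ for $v\in W$. If $\nu$ is also regular, then $\ell(vt^\nu)=\ell(t^\nu)-\ell(v)$, and $vt^\nu$ is shortest in $vt^\nu W$.

Put $J_\nu=\nabla_{t^\nu}[d(\nu)]$ for $\nu$ dominant, and extend this to all of $\Lambda$ so that $J_{\nu+\nu'}\simeq J_\nu*J_{\nu'}$. These are the Wakimoto sheaves. Put $O_\nu=J_\nu*o$, and
$$
\bH_{\le k}=\langle J_\nu*\nabla_v: d(\nu)\le k,\ v\in W\rangle,\qquad
\bM_{\le k}=\langle O_\nu:d(\nu)\le k\rangle .
$$
Define $\bH_{>k}$ and $\bM_{>k}$ in the same way. For $\nu$ regular dominant, let $\nabla^\nu\in\bS$ be the $*$-extension of $\C[d(\nu)]$ from $\Gr^\nu$. Let $\bM^+$ be generated by the $O_\nu$ with $\nu$ regular dominant.

\begin{Lemma}\label{lwak}
\begin{enumerate}
\item Let $Y\subset\Gr$ be closed and $\cI$-stable. Objects of $\bH$ supported over $Y$ lie in $\langle J_\nu*\nabla_v:t^\nu\in Y,\ v\in W\rangle$. Objects of $\bM$ supported on $Y$ lie in $\langle O_\nu:t^\nu\in Y\rangle$.
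\item We have $\Hom(\bH_{\le k},\bH_{>k})=0$ and $\Hom(\bM_{\le k},\bM_{>k})=0$.
\item Let $X\in\bM^+$. Then $\Av X=0$ only if $X=0$. Moreover, $\Av X\simeq\nabla^\nu$ if and only if $X\simeq O_\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\eta$ sufficiently dominant, \eqref{ebruhat} gives $J_\eta*\nabla_w\in\langle J_{\eta+\nu}*\nabla_v:t^\nu v\le w\rangle$. Cancelling $J_\eta$ gives (1) for $\bH$, and convolving with $o$ gives it for $\bM$.

For (2), we may translate and so compare generators with dominant $\nu,\nu'$ and $d(\nu)<d(\nu')$. The first is supported over the closure of $\Gr_\nu$. The second is a $*$-extension from over $\Gr_{\nu'}$, which has larger dimension and so misses that closure.

For (3), note that $X$ has costalks only along the orbits $\Gr_\nu$ with $\nu$ regular dominant. The functor $\Av$ commutes with $!$-restriction to $\cG^+$-orbits. The map $\cI\backslash\Gr_\nu\to\cG^+\backslash\Gr^\nu$ has contractible fibers, since both stabilizers retract onto $M$. So $X$ and $\Av X$ have the same costalks, as $M$-equivariant complexes.
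\end{proof}

If $\eta$ is dominant and $t^\nu$ lies in the closure of $\Gr^\eta$, then $|d(\nu)|\le d(\eta)$, and $d(\nu)=d(\eta)$ only for $\nu=\eta$. We shall combine this with (1) without comment.

\subsection{Descending the filtration}

Let $\bT=\langle Y*X^\vee:X,Y\in\bM\rangle$. This is a two-sided ideal of $\bH$.

\begin{Proposition}\label{pdescend}
For every $k$, we have $\bH=\langle\bT,\bH_{\le k}\rangle$.
\end{Proposition}

\begin{proof}
Fix a regular dominant $\eta$. The cone of the restriction map $\C_{K/M}\to\mathbf 1$ lies in $\langle\Delta_v:v\in W,\ v\ne1\rangle$. For such $v$, the object $\Delta_v*J_\eta$ is a shift of $\nabla_{vt^\eta}$. It is supported over the boundary of $\Gr_\eta$, so it lies in $\bH_{\le d(\eta)-1}$. Since $\C_{K/M}\in\bT$, we obtain $J_\eta\in\langle\bT,\bH_{\le d(\eta)-1}\rangle$.

Convolving with $J_{\nu-\eta}$ on the left and $\nabla_v$ on the right gives $\bH_{\le l}\subset\langle\bT,\bH_{\le l-1}\rangle$ for all $l$. By Lemma~\ref{lwak}(1), every object lies in some $\bH_{\le l}$.
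\end{proof}

\section{The Iwahori module}\label{smod}

In this section we reconstruct $\bM$ from $\bS$.

\subsection{Costandard sheaves}

\begin{Lemma}\label{lcostd}
For $\lambda$ regular dominant, $\pi_*\cO(\lambda)\simeq\nabla^\lambda$.
\end{Lemma}

\begin{proof}
Let $\bS'=\langle\IC_\eta:d(\eta)<d(\lambda)\rangle$. It consists of the sheaves supported on orbits of smaller dimension than $\Gr^\lambda$. An object $F$ is $\nabla^\lambda$ provided that $\Hom(\bS',F)=0$ and there is a map $\IC_\lambda\to F$ with cone in $\bS'$.

Let $\check{\mathfrak n}$ be the nilradical of the Lie algebra of $\chB$. The complex $\Hom(L_\eta\otimes\cO,\pi_*\cO(\lambda))$ is the zero weight space of
$$
\Lambda^\bullet\check{\mathfrak n}^*\otimes L_\eta^*\otimes\C_\lambda\otimes\C[V^-].
$$
On every weight here, $d$ is at least $d(\lambda)-d(\eta)$. This gives the vanishing.

In both types, the weights of $V/V^-$ sum to $2\check\rho$, the sum of the positive roots of $\chH$. For a subset $S$ of these weights, counted with multiplicity, let $\gamma_S$ be its sum. The weights of $V$ are stable under $W$ and under $-1$, so the collection of all $\check\rho-\gamma_S$ is stable under $W$.

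The Koszul resolution of $V^-$ in $V$ builds $\pi_*\cO(\lambda)$ from the objects $R\Gamma(\cB,\cO(\lambda-\gamma_S))\otimes\cO$. By Bott's theorem, each is zero or a shift of $L_\eta\otimes\cO$, where
$$
\eta=w(\lambda+\check\rho-\gamma_S)-\check\rho=w\lambda-\gamma_{S'}
$$
for some $w$ and $S'$. Since $\lambda$ is regular, $d(\eta)<d(\lambda)$ unless $w=1$ and $S$ is empty. So the cone of $L_\lambda\otimes\cO\to\pi_*\cO(\lambda)$ lies in $\bS'$.
\end{proof}

\subsection{The homogeneous coordinate ring}\label{ssring}

By Serre vanishing, we may fix a regular dominant $\lambda$ such that $\cO(k\lambda)$ has no higher direct images under $\pi$ for $k\ge1$. Consider the graded algebra in $\Ind\bS$
$$
\Gamma=\cO\oplus\bigoplus_{k\ge1}\pi_*\cO(k\lambda).
$$
Its relative Proj is $\tV$.

The invertible object $J_\lambda$ defines an action of $\Z$ on $\bM$ which commutes with $\bS$. So $o$ has a graded algebra of inner endomorphisms, with components $\Av O_{k\lambda}$. Keep its positive part and adjoin a unit:
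$$
\Gamma'=\delta\oplus\bigoplus_{k\ge1}\Av O_{k\lambda}.
$$

\begin{Proposition}\label{prigid}
The graded algebras $\Gamma$ and $\Gamma'$ in $\Ind\bS$ are equivalent.
\end{Proposition}

\begin{proof}
By Lemmas~\ref{lcostd} and~\ref{lwak}(3), both have $k$th component $\nabla^{k\lambda}$ for $k\ge1$. A non-unital graded algebra structure on these objects, with all its coherences, involves only the spaces of maps
$$
\nabla^{k_1\lambda}*\cdots*\nabla^{k_r\lambda}\to\nabla^{k\lambda},\qquad k=k_1+\cdots+k_r .
$$
The source restricts to $\C[d(k\lambda)]$ on $\Gr^{k\lambda}$. By adjunction, the Ext groups are $H^*(BM)$. So each mapping space is the discrete set $\C$, and composition is multiplication of scalars.

It therefore suffices to show that in both algebras the product $(\nabla^\lambda)^{*k}\to\nabla^{k\lambda}$ is non-zero. We can then scale the identification of the $k$th components to match these products, and associativity matches the others.

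For $\Gamma$, the product is non-zero because $\chH\times^{\chB}V^-$ is integral. For $\Gamma'$, it is adjoint to the composite
$$
o*(\nabla^\lambda)^{*k}\to O_\lambda*(\nabla^\lambda)^{*(k-1)}\to\cdots\to O_{k\lambda},
$$
in which each arrow is induced by the counit $o*\nabla^\lambda\to O_\lambda$. The counit is an isomorphism on $\Gr_\lambda$. So the cone of each arrow has support of dimension less than $2d(k\lambda)$, and the composite is an isomorphism on $\Gr_{k\lambda}$.
\end{proof}

\subsection{The equivalence}

\begin{Theorem}\label{tM}
There is an $\bS$-linear equivalence $\Psi:\Perf(\tV)\to\bM$ such that $\Psi(\cO(\mu))\simeq O_\mu$ for all $\mu$.
\end{Theorem}

\begin{proof}
Let $\mathbf P$ be the category of graded $\Gamma$-modules in $\Ind\bS$. Restriction to the complement of the vertex of $\Spec\Gamma$ realizes $\QCoh(\tV)$ as a quotient of $\mathbf P$. The kernel is generated, under twists and the action of $\bS$, by the Koszul complex $\mathcal K$ of the sections $L_\lambda\subset\Gamma_1$. These sections have no common zero on $\tV$, so the components $\mathcal K_k$ vanish for $k\gg0$.

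By Proposition~\ref{prigid}, $o$ is a right $\Gamma$-module. We obtain an $\bS$-linear functor
$$
\Phi:\mathbf P\to\Ind\bM,\qquad \Phi(X)=o\otimes_\Gamma X,
$$
which takes the twist of gradings to $J_\lambda*$. If $X$ is compact, the natural map
$$
X_k\to\Av(J_{k\lambda}*\Phi(X))
$$
is an isomorphism for $k\gg0$, since this is so for twists of free modules. For $k\gg0$ we also have $J_{k\lambda}*\Phi(X)\in\bM^+$. So Lemma~\ref{lwak}(3) gives $\Phi(\mathcal K)=0$, and $\Phi$ descends to a functor $\Psi$ on $\QCoh(\tV)$.

By construction, $\Psi$ induces an isomorphism on inner Homs from $\cO(j\lambda)$ to $\cO(k\lambda)$ whenever $j<k$. By ampleness, for fixed $k$ the $\cO(j\lambda)$ with $j<k$ generate $\Perf(\tV)$ over $\bS$. Hence $\Psi$ is fully faithful.

Now fix $\mu$, and let $X=J_{k\lambda}*\Psi(\cO(\mu))$ with $k\gg0$. Then $X\in\bM^+$. By full faithfulness and Lemma~\ref{lcostd},
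$$
\Av X\simeq\pi_*\cO(\mu+k\lambda)\simeq\nabla^{\mu+k\lambda}.
$$
Lemma~\ref{lwak}(3) gives $X\simeq O_{\mu+k\lambda}$, so $\Psi(\cO(\mu))\simeq O_\mu$. These objects generate $\bM$.
\end{proof}

This completes the proof of Theorem~\ref{tmodule}. Comparing the endomorphisms of $o$ and $\cO$ identifies $H^*(BM)$ with the functions on the zero weight space of $V$. So $V_0$ is as described in Section~\ref{ssdual}.

\section{The Hecke category}\label{shecke}

Let $\bE$ be the category of exact $\bS$-linear endofunctors of $\bM$. By Theorem~\ref{tM} and Lemma~\ref{lcoh}, it is monoidally equivalent to $\Coh(\St)$. In this section we show that the action $\bH\to\bE$ is an equivalence.

For $X,Y\in\bM$ and $\Theta\in\bE$, adjunction gives
\begin{equation}\label{etemp}
\Hom_{\bE}(Y*X^\vee,\Theta)=\Hom(Y,\Theta X).
\end{equation}

\subsection{Two properties of endofunctors}

\begin{Lemma}\label{ladj}
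Every $\Theta\in\bE$ has a left adjoint $\Theta^L\in\bE$.
\end{Lemma}

\begin{proof}
The extension of $\Theta$ to $\Ind\bM$ has a continuous right adjoint $\Theta^R$, which is $\bS$-linear since $\bS$ is rigid. For $X,Y\in\bM$, the object $X^\vee*\Theta^RY\simeq(\Theta X)^\vee*Y$ lies in $\bS$. By Lemma~\ref{lcoh}, $\Theta^RY\in\bM$. So every object of $\bE$ has a right adjoint in $\bE$. Conjugating by the duality of $\Perf(\tV)$ gives left adjoints.
\end{proof}

\begin{Proposition}\label{pvanish}
For every $\Theta\in\bE$, there is an integer $l$ such that $\Hom_{\bE}(J_\nu,\Theta)=0$ whenever $d(\nu)\le l$.
\end{Proposition}

\begin{proof}
We keep $\lambda$ and $\Gamma$ from Section~\ref{ssring}. We first show that there is an $l$ with
\begin{equation}\label{ebound}
\Theta(O_{-k\lambda})\in\bM_{>\,l-kd(\lambda)}\qquad\text{for all }k\ge0 .
\end{equation}
By \eqref{ediag}, $\cO(-k\lambda)$ lies in the thick subcategory generated by the objects
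$$
\cO(\mu)\otimes R\Gamma(\cB,\cO(\mu'-k\lambda)),\qquad \mu,\mu'\in\Pi.
$$
By Bott's theorem, each second factor is zero or a shift of some $L_\eta$, where $d(\eta)-kd(\lambda)$ is bounded above independently of $k$. So $\Theta(O_{-k\lambda})$ is built from the objects $\Theta(O_\mu)*\IC_\eta$. Since $O_\nu*\IC_\eta=J_\nu*(o*\IC_\eta)$, convolution with $\IC_\eta$ takes $\bM_{>j}$ to $\bM_{>j-d(\eta)}$. As $\Pi$ is finite, \eqref{ebound} follows.

Next we resolve the identity functor. Any $X\in\QCoh(\tV)$ is the image of the $\Gamma$-module $\bigoplus_{k\ge0}\pi_*X(k\lambda)$. The bar resolution of this module is functorial and $\bS$-linear in $X$. It expresses the identity of $\Ind\bM$ as a colimit of sums of functors $Y*O_{-k\lambda}^\vee$, where $k\ge0$ and
$$
Y=O_{-(j+k)\lambda}*\Gamma_{j_1}*\cdots*\Gamma_{j_r},\qquad j=j_1+\cdots+j_r .
$$
The sheaf $o*\Gamma_{j_1}*\cdots*\Gamma_{j_r}$ is supported on the closure of $\Gr^{j\lambda}$. Hence $Y\in\bM_{\le-kd(\lambda)}$.

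By \eqref{etemp}, $\Hom_{\bE}(J_\nu,\Theta)$ is a limit of products of the complexes $\Hom(J_\nu*Y,\Theta(O_{-k\lambda}))$. If $d(\nu)\le l$, all of them vanish, by \eqref{ebound} and Lemma~\ref{lwak}(2).
\end{proof}

\subsection{The double centralizer theorem}

\begin{proof}[Proof of Theorem~\ref{tcent}]
Fix $F'\in\bH$. The objects $F$ for which
$$
\Hom_{\bH}(F,F')\to\Hom_{\bE}(F,F')
$$
is an isomorphism form a thick subcategory. It contains $\bT$, by \eqref{etemp} and the adjunction of Section~\ref{ssconstr}. It also contains $\bH_{\le k}$ for $k\ll0$, because there both sides vanish. For the left side, this is Lemma~\ref{lwak}(2). For the right side, it is Proposition~\ref{pvanish} applied to the finitely many objects $F'*\nabla_v^{-1}$. By Proposition~\ref{pdescend}, the action is fully faithful. We regard $\bH$ as a thick subcategory of $\bE$.

Now let $\Theta\in\bE$. By Proposition~\ref{pvanish}, we may choose $l$ with $\Hom(\bH_{\le l},\Theta)=0$. By Lemma~\ref{ladj},
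\begin{align*}
\Hom(J_\nu\nabla_v\Theta,\,J_{\nu'}\nabla_{v'})&=\Hom(J_{\nu-\nu'},\,\nabla_{v'}\Theta^L\nabla_v^{-1}),\\
\Hom(J_\nu\nabla_v\Theta,\,\Theta)&=\Hom(J_\nu,\,\Theta\Theta^L\nabla_v^{-1}).
\end{align*}
Apply Proposition~\ref{pvanish} to the finitely many targets on the right. We find a $k$ such that the category $\mathbf L=\langle\bH_{\le l},\,\bH_{\le k}\Theta\rangle$ satisfies
$$
\Hom(\mathbf L,\bH_{>l})=0,\qquad \Hom(\mathbf L,\Theta)=0 .
$$

We have $(Y*X^\vee)\Theta\simeq Y*(\Theta^LX)^\vee$, so $\bT\Theta\subset\bH$. Since $\mathbf 1\in\langle\bT,\bH_{\le k}\rangle$, it follows that
$$
\Theta\in\langle\bH,\,\bH_{\le k}\Theta\rangle=\langle\mathbf L,\bH_{>l}\rangle .
$$
By semiorthogonality, there is a triangle $\Theta'\to\Theta\to F$ with $\Theta'\in\mathbf L$ and $F\in\bH_{>l}$. Both $\Hom(\Theta',\Theta)$ and $\Hom(\Theta',F)$ vanish. Hence $\Theta'=0$, and $\Theta\simeq F$ lies in $\bH$.
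\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{tmain}]
We have monoidal equivalences $\bH\simeq\bE\simeq\Coh(\St)$. The sheaf $\C_{K/M}=o*o^\vee$ acts by $\pi^*\pi_*$, whose kernel is $\cO_{\St}$.

It remains to identify the Wakimoto sheaves. Let $F\in\bH$ correspond to tensoring by $\cO(\mu)$ followed by $J_{-\mu}*$. By Theorem~\ref{tM}, $F*O_\eta\simeq O_\eta$ for all $\eta$. Take $\eta$ sufficiently dominant. By \eqref{ebruhat}, $F*J_\eta$ has costalks only along cells $\Fl_{vt^\nu}$ with $v\in W$ and $\nu$ regular dominant. These cells project isomorphically onto distinct $\cI$-orbits in $\Gr$. So $F*J_\eta$ has the same costalks as its pushforward $F*O_\eta\simeq O_\eta$. Thus $F*J_\eta\simeq J_\eta$, and $F\simeq\mathbf 1$. In other words, $J_\mu$ corresponds to the line bundle $\cO(\mu)$ on the diagonal.
\end{proof}

\begin{thebibliography}{CDMN}

\bibitem[AP]{AP} C. Allday and V. Puppe, \emph{Cohomological methods in transformation groups}, Cambridge University Press, 1993.

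\bibitem[Ar]{Ar} S. Araki, On root systems and an infinitesimal classification of irreducible symmetric spaces, \emph{J. Math. Osaka City Univ.} 13 (1962).

\bibitem[AG]{AG} D. Arinkin and D. Gaitsgory, Singular support of coherent sheaves and the geometric Langlands conjecture, \emph{Selecta Math.} 21 (2015).

\bibitem[AB]{AB} S. Arkhipov and R. Bezrukavnikov, Perverse sheaves on affine flags and Langlands dual group, \emph{Israel J. Math.} 170 (2009).

\bibitem[ABG]{ABG} S. Arkhipov, R. Bezrukavnikov and V. Ginzburg, Quantum groups, the loop Grassmannian, and the Springer resolution, \emph{J. Amer. Math. Soc.} 17 (2004).

\bibitem[BM]{BM} M. Basterra and M. Mandell, Homology of $E_n$ ring spectra and iterated THH, \emph{Algebr. Geom. Topol.} 11 (2011).

\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis and D. Nadler, Integral transforms and Drinfeld centers in derived algebraic geometry, \emph{J. Amer. Math. Soc.} 23 (2010).

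\bibitem[BNP]{BNP} D. Ben-Zvi, D. Nadler and A. Preygel, Integral transforms for coherent sheaves, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.

\bibitem[B]{B} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, \emph{Publ. Math. IH\'ES} 123 (2016).

\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, \emph{Mosc. Math. J.} 8 (2008).

\bibitem[CD]{CD} H. Chen and G. Dhillon, A Langlands dual realization of coherent sheaves on the nilpotent cone, arXiv:2310.10539.

\bibitem[CDMN]{CDMN} T.-H. Chen, S. Devalapurkar, M. Macerato and D. Nadler, Relative Langlands duality for linear periods, arXiv:2610.31771.

\bibitem[CMNO]{CMNO} T.-H. Chen, M. Macerato, D. Nadler and J. O'Brien, Quaternionic Satake equivalence, arXiv:2207.04078.

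\bibitem[CN]{CN} T.-H. Chen and D. Nadler, Real groups, symmetric varieties and Langlands duality, arXiv:2403.13995.

\bibitem[CO]{CO} T.-H. Chen and J. O'Brien, Lorentzian and octonionic Satake equivalence, arXiv:2409.03969.

\bibitem[CY]{CY} T.-H. Chen and L. Yi, Singularities of orbit closures in loop spaces of symmetric varieties, arXiv:2310.20006.

\bibitem[D]{D} S. Devalapurkar, ku-theoretic spectral decompositions for spheres and projective spaces, arXiv:2402.03995.

\bibitem[DT]{DT} G. Dhillon and J. Taylor, The universal monodromic Arkhipov--Bezrukavnikov equivalence, arXiv:2501.14156.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers and O. Randal-Williams, Cellular $E_k$-algebras, arXiv:1805.07184.

\bibitem[HM]{HM} C. Heyer and L. Mann, 6-functor formalisms and smooth representations, arXiv:2410.13038.

\bibitem[K]{K} S. Kato, An exotic Deligne--Langlands correspondence for symplectic groups, \emph{Duke Math. J.} 148 (2009).

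\bibitem[KLV]{KLV} D. Kazhdan, M. Larsen and Y. Varshavsky, The Tannakian formalism and the Langlands conjectures, \emph{Algebra Number Theory} 8 (2014).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, \emph{Invent. Math.} 87 (1987).

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[L]{L} J. Lurie, Rotation invariance in algebraic $K$-theory, preprint, 2015.

\bibitem[LT]{LT} J. Lurie and H. L. Tanaka, Associative algebras and broken lines, arXiv:1805.09587.

\bibitem[MR]{MR} I. Mirkovi\'c and S. Riche, Iwahori--Matsumoto involution and linear Koszul duality, \emph{Int. Math. Res. Not.} (2015).

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, \emph{Ann. of Math.} 166 (2007).

\bibitem[Mi]{Mi} S. Mitchell, Quillen's theorem on buildings and the loops on a symmetric space, \emph{Enseign. Math.} 34 (1988).

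\bibitem[N]{N} D. Nadler, Perverse sheaves on real loop Grassmannians, \emph{Invent. Math.} 159 (2005).

\end{thebibliography}

\end{document}
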